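\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tq}{\tilde q}
\newcommand{\tr}{\tilde r}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\les}{\lesssim}

\begin{document}
\title[Inhomogeneous Strichartz estimates for the wave equation]{The range of inhomogeneous Strichartz estimates for the wave equation and cone multipliers with negative index in mixed norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to the boundary, the set of all exponents $(q,r,\tq,\tr)$ for which the inhomogeneous Strichartz estimate for the wave equation holds in space dimensions $n\ge4$. It is an explicit polytope. It is larger than the range of Foschi and Taggart, and smaller than the range allowed by the classical counterexamples. We treat the retarded solution operator as a cone multiplier with negative index. The main step is an $L^4$-estimate for its dyadic pieces, which comes from the energy flux through light cones.
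\end{abstract}

\maketitle

\section{Introduction}

This article determines which space-time Lebesgue norms of a wave are controlled by Lebesgue norms of its source. The retarded solution of $(\partial_t^2-\Delta)u=F$ in $\R\times\R^n$ is
\[
u(t)=\int_{-\infty}^t\frac{\sin((t-s)|D|)}{|D|}F(s)\,ds,\qquad |D|=\sqrt{-\Delta}.
\]
The \emph{inhomogeneous Strichartz estimate} is the inequality
\begin{equation}\label{eq:S}
\big\||D|^{1-\mu}u\big\|_{L^q_tL^r_x}\les\|F\|_{L^{\tq'}_tL^{\tr'}_x},\qquad
\mu=n\Big(1-\frac1r-\frac1{\tr}\Big)-\frac1q-\frac1{\tq}.
\end{equation}
Scaling dictates the value of $\mu$. We read \eqref{eq:S} as an a priori estimate for $F$ with compact support in time and with spatial frequencies in a compact subset of $\R^n\setminus\{0\}$.

Consider the two symmetric conditions
\begin{align}
\frac1q+\frac1{\tq}&\le1,\tag{C1}\label{C1}\\
\frac1q+\frac1{\tq}&\le\frac{n-1}2\Big(1-\frac1r-\frac1{\tr}\Big),\tag{C2}\label{C2}
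\end{align}
and the four conditions
\begin{align}
\frac1q+\frac{n-1}r&\le\frac{n-1}2,\tag{C3}\label{C3}\\
\frac1q+\frac1{\tq}+\frac{n-1}r&\le\frac n2,\tag{C4}\label{C4}\\
\frac1{\tq}+\frac{n-2}r&\le\frac{n-1}2,\tag{C5}\label{C5}\\
\frac2q+\frac1{\tq}+\frac{2n-3}r&\le n-1.\tag{C6}\label{C6}
\end{align}
The \emph{dual} of a condition is obtained by exchanging $(q,r)$ and $(\tq,\tr)$. Our main result is:

\begin{theorem}\label{thm:Main}
Let $n\ge4$, $1<q,\tq<\infty$, and $1\le r,\tr\le\infty$.
\begin{itemize}
\item[(i)] If \eqref{eq:S} holds, then \eqref{C1}--\eqref{C6} and their duals hold.
\item[(ii)] If \eqref{C1}--\eqref{C6} and their duals hold with strict inequality, then \eqref{eq:S} holds.
\end{itemize}
\end{theorem}

When both pairs are admissible for the homogeneous estimate, \eqref{eq:S} is part of the theory completed by Keel--Tao \cite{KT}. Oberlin \cite{Oberlin} and Harmse \cite{Harmse} treated $q=r$, $\tq=\tr$ and found that admissibility is not necessary. To our knowledge, the widest range in the literature is due to Foschi \cite{Foschi}, whose abstract theorem was adapted to the wave equation by Taggart \cite{Taggart}. Vilela \cite{Vilela} independently found the corresponding range for the Schr\"odinger equation. In the case of equality in \eqref{C2}, and apart from endpoints, these results require \eqref{C1}, \eqref{C3} and its dual, and in addition
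\begin{equation}\label{eq:FT}
\frac{n-3}r\le\frac{n-1}{\tr},\qquad\frac{n-3}{\tr}\le\frac{n-1}r.
\end{equation}
For $n\le3$ this is no restriction, and the range is known up to the boundary. For $n\ge4$, all estimates obtained in this way and by Sobolev embedding satisfy
\begin{equation}\label{eq:Old}
\frac1q+\frac1{\tq}+\frac{n-2}r\le\frac{n-1}2
\end{equation}
and its dual. Bez--Cunanan--Lee \cite{BCL} proved estimates in some critical cases, and they record the determination of the full range as an open problem.

Theorem \ref{thm:Main} shows that \eqref{eq:Old} is not necessary. It is replaced by \eqref{C4}--\eqref{C6}, which we have not found in the literature on the wave equation. When \eqref{C2} is an equality, \eqref{C4} and \eqref{C5} take the form of necessary conditions known for the Schr\"odinger equation in $\R^{n-1}$; see \cite{Foschi,Vilela}, and \cite{KohSeo,LeeSeo} for further examples for that equation.

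\medskip

We deduce Theorem \ref{thm:Main}(ii) from a bound at unit frequency. For $m\in C_c^\infty(\{\frac12<|\xi|<2\})$ let
\[
U(t)=e^{-it|D|}m(D),\qquad \cW F(t)=\int_{-\infty}^tU(t-s)F(s)\,ds.
\]
The space-time symbol of $\cW$ is $-i\,m(\xi)(\xi_0+|\xi|-i0)^{-1}$. So $\cW$ is a Bochner--Riesz operator of index $-1$ for the light cone. For this operator we also reach the faces given by \eqref{C1} and \eqref{C2}.

\begin{theorem}\label{thm:Cone}
Let $n\ge4$, $1<q,\tq<\infty$, and $1\le r,\tr\le\infty$. Assume that \eqref{C3}--\eqref{C6} and their duals hold with strict inequality, and that \eqref{C1} and \eqref{C2} hold with at most one equality. Then $\cW:L^{\tq'}_tL^{\tr'}_x\to L^q_tL^r_x$ is bounded.
\end{theorem}

For example, if $n=4$, then $\cW$ maps $L^q_tL^1_x$ to $L^q_tL^r_x$ for $3\le q\le6$ and all $r>3$, whereas \eqref{eq:Old} requires $r\ge4$. On the face \eqref{C2}, the restriction \eqref{eq:FT} on the spatial exponents is replaced by $|\frac1r-\frac1{\tr}|<\frac1{n-1}$; see Figure \ref{fig}. We do not decide the remaining boundary cases.

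\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.6]
\fill[gray!40] (6,2)--(4,0)--(3,1)--cycle;
\fill[gray!40] (2,6)--(0,4)--(1,3)--cycle;
\draw[->] (0,0)--(7,0) node[right]{$\frac1r$};
\draw[->] (0,0)--(0,7) node[above]{$\frac1{\tr}$};
\draw (6,6)--(6,2)--(4,0)--(0,4)--(2,6)--cycle;
\draw[dashed] (6,2)--(3,1); \draw[dashed] (2,6)--(1,3);
\draw[dotted] (6,2)--(6,0) node[below]{$\frac12$};
\draw[dotted] (3,1)--(3,0) node[below]{$\frac14$};
\draw[dotted] (2,6)--(0,6) node[left]{$\frac12$};
\node[below] at (4,0) {$\frac13$};
\end{tikzpicture}
\caption{Spatial exponents on the face \eqref{C2} for $n=4$. The shaded triangles are new.}
\label{fig}
\end{figure}

The frame of the proof resembles the method that Mandel--Schippa \cite[Sections 4 and 6]{MS} use for Bochner--Riesz operators with negative index on non-elliptic surfaces and cones, building on \cite{Lee,CKLS}. The multiplier is split into pieces whose kernels live at distance $R$ from the origin. Each piece is bounded by playing an $L^2$-estimate against a kernel estimate. The pieces are added by Bourgain's summation argument, and the tip of the cone is reached by Littlewood--Paley decomposition and scaling.

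In mixed norms, interpolation between the $L^2$-estimate and the kernel estimate stops at \eqref{eq:FT}. We use the two estimates on different factors of a product. The kernel estimate dominates one factor by a superposition of thickened light cones. The square of the other factor is integrated over each of these cones with the energy flux. The resulting $L^4$-bound is efficient for wave packets that pass little mass of the source. A covering argument shows that the other packets carry little energy.

Several ideas in this step come from elsewhere. The angular Whitney decomposition is that of Tao--Vargas--Vega \cite{TVV}. Energy estimates on transversal light cones were used for bilinear restriction by Tao \cite{Tao}. Sorting wave packets by the mass near their tubes follows Guth--Iosevich--Ou--Wang \cite{GIOW}, and density decompositions for sums of spherical shells appear in Heo--Nazarov--Seeger \cite{HNS}. We need no bilinear restriction or decoupling theorem.

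\medskip

\emph{Outline of the paper.} In Section \ref{sec:Reduction} we derive Theorems \ref{thm:Main}(ii) and \ref{thm:Cone} from one estimate for normalized sources. Section \ref{sec:Packets} collects properties of wave packets and light cones. The estimate for normalized sources is proved in Section \ref{sec:Sources}. Section \ref{sec:Necessary} contains the counterexamples.

\section{Reduction to dyadic pieces of the cone multiplier}\label{sec:Reduction}

In this section we prove the positive results, taking Proposition \ref{prop:Vertex} for granted. Throughout, $d=n-1\ge3$, $\langle a\rangle=1+|a|$, and
\begin{gather*}
\gamma=\frac12-\frac1r,\qquad\tg=\frac12-\frac1{\tr},\qquad\Sigma=\frac1q+\frac1{\tq},\\
\kappa=\Sigma-\frac d2(\gamma+\tg),\qquad\zeta=\frac{d-2}r-\frac d{\tr}=d\tg-1-(d-2)\gamma.
\end{gather*}
Thus \eqref{C2} reads $\kappa\le0$, and the first inequality in \eqref{eq:FT} reads $\zeta\le0$. We use the classical dispersive estimate
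\begin{equation}\label{eq:Disp}
\|U(t)\|_{L^{r'}\to L^r}\les\langle t\rangle^{-d\gamma},\qquad2\le r\le\infty,
\end{equation}
and the estimate of Keel--Tao \cite[Theorem 1.2]{KT}:
\begin{equation}\label{eq:KT}
\Big\|\int U(-s)F(s)\,ds\Big\|_{L^2}\les\|F\|_{L^{\tq'}_tL^{\tr'}_x}\qquad\text{if }0\le\frac1{\tq}=\frac d2\tg\le\frac12.
\end{equation}

\subsection{Dyadic pieces and normalized sources}

Choose $\varphi\in C_c^\infty((2,8))$ with $\sum_{j\in\Z}\varphi(2^{-j}t)=1$ for $t>0$. For $R\ge1$ set
\[
\cW_RF(t)=\int\varphi\Big(\frac{t-s}R\Big)U(t-s)F(s)\,ds.
\]
We write $\|\cW_R\|$ for the norm from $L^{\tq'}_tL^{\tr'}_x$ to $L^q_tL^r_x$. As $\cW_R$ is a convolution, this norm does not change when $(q,r)$ and $(\tq,\tr)$ are exchanged.

\begin{proposition}\label{prop:Dyadic}
Let $1<q,\tq<\infty$, $\Sigma\le1$, and $2\le r\le\tr\le\infty$. Then $\|\cW_R\|\les R^\kappa$ in each of the following cases:
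\begin{itemize}
\item[(a)] $\zeta\le0$ and $\frac1{\tq}\ge\frac d2(\tg-\gamma)$;
\item[(b)] $0<\zeta<2\gamma$, \ $(d-1)\zeta<1-2\gamma$, \ $\frac1q>\frac\zeta2$, \ and \ $\frac1{\tq}>\frac12-\gamma+\zeta$.
\end{itemize}
\end{proposition}

Case (a) is Foschi's local estimate \cite{Foschi}. Case (b) is new.

\begin{definition}
Let $0<L\le R$, $N\ge1$, and $\delta=NR^{-1/2}$. An \emph{$(L,N)$-source} is a function $F$ which vanishes for $s$ outside a set $E\subset[0,R]$ with $|E|\le L$, and which satisfies
\[
\|F(s)\|_{L^1}\le1,\qquad\|F(s)\|_{L^2}^2\le\delta^d\qquad\text{for all }s.
\]
\end{definition}

From now on $J=[2R,9R]$, and $v(t)=\int_0^RU(t-s)F(s)\,ds$ denotes the free wave generated by $F$. For an $(L,N)$-source, \eqref{eq:Disp} and Plancherel's theorem give
\begin{gather}
\|v(t)\|_{L^2}^2\les\iint_{E\times E}\min\big(|s-s'|^{-d/2},\delta^d\big)\,ds\,ds'\les L\delta^{d-2},\label{eq:Energy}\\
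\|v\|_{L^\infty(J\times\R^n)}\les LR^{-d/2}.\label{eq:Sup}
\end{gather}
The following third bound is proved in Section \ref{sec:Sources}.

\begin{proposition}\label{prop:Vertex}
There is $C=C(n)$ such that every $(L,N)$-source satisfies
\[
\|v\|_{L^{2d}_t(J;L^{2d/(d-1)}_x)}\les(\log2N)^C\,R^{\frac{2-d}{2d}}L^{\frac{d-1}{2d}}\delta^{\frac{d-3}2}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:Dyadic}]
It suffices to show
\begin{equation}\label{eq:Local}
\|v\|_{L^q_t(J;L^r_x)}\les R^\kappa\|F\|_{L^{\tq'}_t([0,R];L^{\tr'}_x)}.
\end{equation}
Indeed, if $F$ is supported in $0\le s\le R$, then $\cW_RF$ is supported in $t\in J$. Fourier inversion writes $\varphi((t-s)/R)$ as an integrable superposition of products $e^{i\sigma t/R}e^{-i\sigma s/R}$, and these factors do not affect the norms. The translates of $[0,R]$ can be summed because $\tq'\le q$.

We describe exponents by $(\frac1q,\gamma,\frac1{\tq},\tg)$. Note that $\kappa$ is affine in these variables. By H\"older's inequality, \eqref{eq:Local} persists when $\frac1q$ or $\frac1{\tq}$ is increased.

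(a) By \eqref{eq:Disp} and \eqref{eq:KT}, \eqref{eq:Local} holds at $(0,\frac12,0,\frac12)$ and at $(0,0,\frac d2\sigma,\sigma)$ for $0\le\sigma\le\frac1d$. Since $\gamma\le\tg$ and $\zeta\le0$, we can write $\tg=\gamma+(1-2\gamma)\sigma$ with such a $\sigma$. Complex interpolation with weights $2\gamma$ and $1-2\gamma$ gives \eqref{eq:Local} at $(0,\gamma,\frac d2(\tg-\gamma),\tg)$, which suffices.

(b) For $(L,N)$-sources consider the bound
\begin{equation}\label{eq:Restricted}
\|v\|_{L^q_t(J;L^r_x)}\les(\log2N)^CR^\kappa L^{1/\tq'}\delta^{d/\tr}.
\end{equation}
By \eqref{eq:Energy}, \eqref{eq:Sup}, and Proposition \ref{prop:Vertex}, it holds at
\[
\Big(0,0,\frac12,\frac1d\Big),\qquad\Big(0,\frac12,0,\frac12\Big),\qquad\Big(\frac1{2d},\frac1{2d},\frac{d+1}{2d},\frac3{2d}\Big).
\]
All three points satisfy $\frac1q=\frac\zeta2$ and $\frac1{\tq}=\frac12-\gamma+\zeta$. Their coordinates $(\gamma,\zeta)$ are $(0,0)$, $(\frac12,0)$, and $(\frac1{2d},\frac1d)$. These are the vertices of the triangle given by the first two conditions in (b). By H\"older's inequality and $L\le R$, \eqref{eq:Restricted} holds on the convex hull of the three points, and it persists when $\frac1q$ or $\frac1{\tq}$ is increased. So it holds whenever (b) does.

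The conditions (b) are open. Hence we may use \eqref{eq:Restricted} with $\frac1{\tq}-\eta$ and $\tg+\eta$ in place of $\frac1{\tq}$ and $\tg$, for some $\eta>0$. This multiplies the right-hand side by $(L/R)^\eta N^{-d\eta}$, and so
\begin{equation}\label{eq:Gain}
\|v\|_{L^q_t(J;L^r_x)}\les\Big(\frac L{RN}\Big)^\eta R^\kappa L^{1/\tq'}\delta^{d/\tr}.
\end{equation}

Now let $F$ be general. Put $p=\tr'\in(1,2)$ and $h(s)=\|F(s)\|_{L^p}$, and normalize $\|h\|_{L^{\tq'}}=R^{1/\tq'}$. Let $\delta_j=2^jR^{-1/2}$. Let $F_0$ be the part of $F$ where $|F|\le h\delta_0^{d/p}$. For $j\ge1$, let $F_j$ be the part where $h\delta_{j-1}^{d/p}<|F|\le h\delta_j^{d/p}$.

We have $\|F_0(s)\|_{L^{r'}}\le h(s)R^{-\frac d2(\tg-\gamma)}$. So \eqref{eq:Disp} and H\"older's inequality in time bound the contribution of $F_0$ by $CR^{\kappa+1/\tq'}$. For $j\ge1$,
\[
\|F_j(s)\|_{L^1}\les h(s)\delta_j^{-d/\tr},\qquad\|F_j(s)\|_{L^2}^2\le h(s)^2\delta_j^{d-2d/\tr}.
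\]
Split $[0,R]$ into $E_0=\{h\le1\}$ and $E_i=\{2^{i-1}<h\le2^i\}$, $i\ge1$. Then $|E_i|\le L_i:=R\min(1,2^{-(i-1)\tq'})$, and a fixed multiple of $2^{-i}\delta_j^{d/\tr}1_{E_i}F_j$ is an $(L_i,2^j)$-source. By \eqref{eq:Gain}, $1_{E_i}F_j$ contributes at most $C2^{-\eta(i+j)}R^{\kappa+1/\tq'}$. Summation gives \eqref{eq:Local}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Cone}}

We use the following form of Bourgain's summation argument; compare \cite[Section 4]{MS} and \cite{Foschi}.

\begin{lemma}\label{lem:Sum}
Let $X,Y$ be Banach spaces, $1<q,\tq<\infty$, and $\Sigma<1$. Suppose that for every $(q_1,\tq_1)$ near $(q,\tq)$ the linear operators $\mathcal T_j$, $j\in\Z$, satisfy
\[
\|\mathcal T_j\|_{L^{\tq_1'}(\R;X)\to L^{q_1}(\R;Y)}\les2^{j(\frac1{q_1}+\frac1{\tq_1}-\Sigma)}.
\]
Then $\sum_j\mathcal T_j$ is bounded from $L^{\tq'}(\R;X)$ to $L^q(\R;Y)$.
\end{lemma}

\begin{proof}
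Take $(q_1,\tq_1)$ near $(q,\tq)$ with $\frac1{q_1}+\frac1{\tq_1}=\Sigma$, and let $\|F(s)\|_X\le1_E(s)$. Changing $\frac1{\tq_1}$ by $\pm\eta$ gives
\[
\|\mathcal T_jF\|_{L^{q_1}(Y)}\les|E|^{1/\tq_1'}\min\big(2^j/|E|,\,|E|/2^j\big)^\eta.
\]
This is summable in $j$, so the sum maps $L^{\tq_1',1}(X)$ to $L^{q_1}(Y)$. Real interpolation between two such points gives $L^{\tq',q}(X)\to L^q(Y)$. Finally, $L^{\tq'}\subset L^{\tq',q}$.
\end{proof}

By \eqref{C3} and its dual, $r,\tr>2$. The kernel of $\cW-\sum_{j\ge0}\cW_{2^j}$ is bounded, supported in $0\le t\le4$, and rapidly decreasing in $x$. Young's inequality handles this part. It remains to sum the $\cW_{2^j}$.

\emph{The case $\kappa=0$.} By symmetry let $r\le\tr$. We have
\[
\Sigma=\frac12+(d-1)\gamma+\frac\zeta2.
\]
With this identity, the strict forms of \eqref{C3}, \eqref{C4}, \eqref{C5}, \eqref{C6} become, in this order,
\[
\frac1{\tq}>\frac d2(\tg-\gamma),\qquad\zeta<2\gamma,\qquad\frac1q>\frac\zeta2,\qquad\frac1{\tq}>\frac12-\gamma+\zeta.
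\]
Moreover, $(d-1)\zeta+2\gamma<\zeta+(2d-2)\gamma=2\Sigma-1\le1$. So Proposition \ref{prop:Dyadic} gives
\begin{equation}\label{eq:Uniform}
\|\cW_R\|\les1,
\end{equation}
and this is true also for $\Sigma=1$. Under the hypotheses of the theorem, $\kappa=0$ implies $\Sigma<1$. Then Proposition \ref{prop:Dyadic} applies to all nearby time exponents with $r,\tr$ fixed, and Lemma \ref{lem:Sum} finishes the proof.

\emph{The case $\kappa<0$.} The strict forms of \eqref{C3}--\eqref{C6} say that $\gamma>g$, where
\[
g=\max\Big\{\frac1{dq},\ \frac{\Sigma-\frac12}d,\ \frac{\frac1{\tq}-\frac12}{d-1},\ \frac{\frac1q+\frac1{2\tq}-\frac14}{d-\frac12}\Big\}.
\]
Their duals say that $\tg>\tilde g$, with $q$ and $\tq$ exchanged. From $\Sigma\le1<\frac d2$ we get $0<g,\tilde g<\Sigma/d$. Hence the open segment from $(g,\tilde g)$ to $(\gamma,\tg)$ contains a point $(\gamma_1,\tg_1)$ with $\frac d2(\gamma_1+\tg_1)=\Sigma$. At this point \eqref{eq:Uniform} holds.

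For $r=\tr=\infty$ and the same time exponents, \eqref{eq:Disp} gives $\|\cW_R\|\les R^{\Sigma-d/2}\le R^{-1/2}$. We interpolate these two bounds with a small weight on the second one. Since $\gamma_1<\gamma$ and $\tg_1<\tg$, Bernstein's inequality then yields $\|\cW_R\|\les R^{-\eta}$ at the given exponents, for some $\eta>0$. This is summable. \qed

\subsection{Proof of Theorem \ref{thm:Main}(ii)}

Choose a real $\beta\in C_c^\infty((\frac12,2))$ with $\sum_j\beta(2^j\lambda)=1$ for $\lambda>0$, and let
\[
\mathcal T_jF(t)=\int_{-\infty}^te^{-i(t-s)|D|}|D|^{-\mu}\beta(2^j|D|)F(s)\,ds.
\]
Theorem \ref{thm:Cone} applies to $\mathcal T_0$ for all $(q_1,\tq_1)$ near $(q,\tq)$, with $r,\tr$ fixed. By scaling, the $\mathcal T_j$ satisfy the hypothesis of Lemma \ref{lem:Sum} with $X=L^{\tr'}$ and $Y=L^r$. Complex conjugation gives the same bound for $e^{i(t-s)|D|}$, and \eqref{eq:S} follows. \qed

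\section{Properties of wave packets and light cones}\label{sec:Packets}

This section prepares the proof of Proposition \ref{prop:Vertex}. After a finite partition of unity and a rotation, we may assume that $m$ is supported in $|\xi'|\le\xi_n$, where $\xi=(\xi',\xi_n)\in\R^d\times\R$. We write $z=(t,x)$ and $w=(s,y)$.

\subsection{Wave packets}

For a unit vector $\omega$ let
\[
\Phi_\omega(t,x)=1+|t-x\cdot\omega|+R^{-1}|x-t\omega|^2.
\]
This function is even, and it satisfies
\begin{align}
\Phi_\omega(z+z')&\le2\Phi_\omega(z)\Phi_\omega(z'),\label{eq:Phi1}\\
\Phi_\omega(t,x)&\sim\Phi_{\omega'}(t,x)&&\text{if }|\omega-\omega'|\le R^{-1/2},\ |t|\le R,\label{eq:Phi2}\\
\big|t-|x|\big|&\le2\Phi_\omega(t,x)&&\text{if }t\ge R.\label{eq:Phi3}
\end{align}
The last two properties follow from the identities
\begin{gather*}
x\cdot(\omega-\omega')=(x-t\omega)\cdot(\omega-\omega')+t(1-\omega\cdot\omega'),\\
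t^2-|x|^2=2t(t-x\cdot\omega)-|x-t\omega|^2.
\end{gather*}

Take a real $\chi\in C_c^\infty((-1,1)^d)$ with $\sum_{k\in\Z^d}\chi(\cdot-k)^2=1$, and $\beta_1\in C_c^\infty((\frac14,4))$ with $\beta_1=1$ on $[\frac12,2]$. For $k\in\Z^d$ put
\[
\chi_k(\xi)=1_{\xi_n>0}\,\chi(R^{1/2}\xi'/\xi_n-k),\qquad\omega_k=\frac{(R^{-1/2}k,1)}{|(R^{-1/2}k,1)|}.
\]
We only use those $k$ for which $m\chi_k\not\equiv0$. They satisfy $|k|\les R^{1/2}$, so that $|\omega_k-\omega_{k'}|\sim R^{-1/2}|k-k'|$.

The support of $\beta_1(|\xi|)\chi_k(\xi)$ lies in a box $P_k$ with one side $\sim1$ along $\omega_k$ and $d$ sides $\sim R^{-1/2}$. Let $\mathcal L_k$ be the lattice for which $(|P_k|^{-1/2}e^{-ia\cdot\xi})_{a\in\mathcal L_k}$ is the Fourier basis of $L^2(P_k)$. A \emph{packet} is a pair $T=(k,a)$ with $a\in\mathcal L_k$. Its \emph{axis} is $x_T(t)=a+t\omega_k$. We set $\Phi_T(t,x)=\Phi_{\omega_k}(t,x-a)$ and
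\[
\phi_T(t,x)=(2\pi)^{-n/2}|P_k|^{-1/2}\int e^{i(x-a)\cdot\xi-it|\xi|}\beta_1(|\xi|)\chi_k(\xi)\,d\xi.
\]
Define $\psi_T$ in the same way with $\overline{m(\xi)}$ in place of $\beta_1(|\xi|)$. Expanding $\chi_k\widehat{v(0)}$ in a Fourier series on $P_k$, we find
\begin{equation}\label{eq:Expansion}
v=\sum_Tc_T\phi_T,\qquad c_T=\int F\,\overline{\psi_T}\,dw,\qquad\sum_T|c_T|^2=\|v(0)\|_{L^2}^2.
\end{equation}
For a family $\T$ of packets let $v_\T=\sum_{T\in\T}c_T\phi_T$ and $\cE(\T)=\sum_{T\in\T}|c_T|^2$. By Plancherel's theorem,
\begin{equation}\label{eq:Bessel}
\|v_\T(t)\|_{L^2}^2\les\cE(\T).
\end{equation}

For $|t|\le9R$, the function $t(|\xi|-\xi\cdot\omega_k)$ has bounded derivatives on the support of the amplitude after $P_k$ is rescaled to the unit cube. Integration by parts gives the usual bound
\begin{equation}\label{eq:Decay}
|\phi_T|+|\psi_T|\les R^{-d/4}\Phi_T^{-M}\qquad(|t|\le9R)
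\end{equation}
for every $M$. We fix $M=2n+3$. Since $n>1+\frac d2$, we also have
\begin{equation}\label{eq:Sums}
\sum_{a\in\mathcal L_k}\Phi_{(k,a)}(z)^{-n}\les1,\qquad\int\Phi_T(t,x)^{-n}\,dx\les R^{d/2}.
\end{equation}

\subsection{Energy flux through a light cone}

The next lemma is a version of the energy estimate on transversal cones from \cite{Tao}. We need the dependence on the angle, and we give a direct proof.

\begin{lemma}\label{lem:Flux}
Let $\omega,\omega'$ be unit vectors and $\varepsilon=|\omega-\omega'|>0$. Let $V(t)=e^{-it|D|}f$, where $f\in L^2$ and $\hat f$ is supported in $\{\frac14\le|\xi|\le4,\ |\frac\xi{|\xi|}-\omega'|\le\frac\varepsilon3\}$. Then, for all $(s,y)\in\R^{1+n}$,
\[
\int_{|\frac x{|x|}-\omega|\le\frac\varepsilon3}|V(s+|x|,y+x)|^2\,dx\les\varepsilon^{-2}\|f\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}
We may take $(s,y)=0$. A smooth solution $G$ of the free wave equation satisfies
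\[
\frac d{dt}\int_{|x|<t}|\nabla_{t,x}G|^2\,dx=\int_{|x|=t}\Big|\nabla_xG+\frac x{|x|}\partial_tG\Big|^2\,d\sigma.
\]
So the integral of the right-hand side over $t>0$ is at most $\|\nabla_{t,x}G(0)\|_{L^2}^2$. Put
\[
e=\frac{\omega'-\omega}\varepsilon,\qquad b(\xi)=e\cdot\Big(\frac\xi{|\xi|}-\omega\Big),\qquad p(x)=e\cdot\Big(\frac x{|x|}-\omega\Big).
\]
Then $b\ge2\varepsilon/3$ on the support of $\hat f$, and $|p|\le\varepsilon/3$ on the domain of integration. For $l\ge0$ let $G=|D|^{-1}b(D)^{-l-1}V$. The $e$-component of $\nabla_xG+\frac x{|x|}\partial_tG$ equals $iV_l$, where $V_l=(b(D)-p(x))b(D)^{-l-1}V$. Hence
\[
\int_{\R^n}|V_l(|x|,x)|^2\,dx\le2(2\varepsilon/3)^{-2l-2}\|f\|_{L^2}^2.
\]
On the domain of integration, the series $\sum_lp^lV_l$ telescopes to $V$. Its remainder $p^lb(D)^{-l}V$ is $O(2^{-l}\|\hat f\|_{L^1})$. The triangle inequality gives the claim.
\end{proof}

\section{Estimates for normalized sources}\label{sec:Sources}

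Here we prove Proposition \ref{prop:Vertex}. Let $F$ be an $(L,N)$-source. For a line $\ell(s)=a+s\omega$ with $|\omega|=1$ define the density
\[
\cM(\ell)=\sup_{\rho\ge R^{1/2}}\frac1\rho\int_{|y-\ell(s)|\le\rho}|F(w)|\,dw,
\]
and put $\cM(T)=\cM(x_T)$. Since $\|F\|_{L^1}\le R$, we have $\cM\le R^{1/2}$. For $H>0$ let
\[
\lambda(H)=\log(2+R^{1/2}/H).
\]

\subsection{Packets of low density}

\begin{proposition}\label{prop:Light}
If $\cM(T)\le H$ for all $T\in\T$, then
\[
\|v_\T\|_{L^4(J\times\R^n)}^4\les\lambda(H)^2R^{2-d}H^2\,\cE(\T).
\]
\end{proposition}

\begin{proof}
We may assume that $\T$ is finite.

\emph{Step 1: Whitney decomposition.} A cube of level $i\ge0$ is a non-empty set of indices of the form $\tau=\{k:\lfloor2^{-i}k\rfloor=l\}$, $l\in\Z^d$. Two cubes of the same level are \emph{close} if $|l-l'|_\infty\le A$, where $A=A(n)$ is a large integer. Close cubes have close parents. For $i\ge1$ write $\tau\sim\tau'$ if the cubes are not close but their parents are. For $i=0$ write $\tau\sim\tau'$ if the parents are close. Every pair $(k,k')$ lies in exactly one product $\tau\times\tau'$ with $\tau\sim\tau'$.

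Let $\T_\tau=\{(k,a)\in\T:k\in\tau\}$ and $v_\tau=v_{\T_\tau}$. Let $\omega_\tau$ be one of the $\omega_k$ with $k\in\tau$. At level $i$ put
\[
\nu=2^iR^{-1/2},\qquad\rho=R\nu=2^iR^{1/2},\qquad\mathfrak m=\min(\rho H,R).
\]
For $\tau\sim\tau'$ we have $|\omega_\tau-\omega_{\tau'}|\les A\nu$, and also $|\omega_\tau-\omega_{\tau'}|\gtrsim A\nu$ if $i\ge1$. The spatial frequencies of $v_\tau v_{\tau'}$ make an angle $O(A\nu)$ with $\omega_\tau$. At a fixed level these frequency sets overlap boundedly. Therefore
\begin{equation}\label{eq:Whitney}
\|v_\T\|_{L^4(J\times\R^n)}^2\les\sum_{i\ge0}\Big(\sum_{\tau\sim\tau'\text{ of level }i}\|v_\tau v_{\tau'}\|_{L^2(J\times\R^n)}^2\Big)^{1/2}.
\end{equation}
The hypothesis enters through the following bound, obtained by splitting $|y-x_T(s)|$ dyadically:
\begin{equation}\label{eq:Mass}
\int|F(w)|\Big\langle\frac{y-x_T(s)}\rho\Big\rangle^{-2}dw\les\mathfrak m\qquad(T\in\T).
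\end{equation}

\emph{Step 2: Kernel estimates.} Let $\Gamma_\tau=\sum_{k\in\tau}\Phi_{\omega_k}^{-n-2}$. For $R\le t\le9R$ the points $t\omega_k$ are $\gtrsim R^{1/2}$ apart, so $\sum_k\Phi_{\omega_k}(t,x)^{-n}\les1$. With \eqref{eq:Phi3} we get, for these $t$ and a constant $C_0=C_0(n)$,
\begin{align}
\Gamma_\tau(t,x)&\les\langle t-|x|\rangle^{-2},\label{eq:G1}\\
\Gamma_\tau(t,x)&\les\big(R^{-1/2}|x-t\omega_\tau|\big)^{-4}\qquad\text{if }|x-t\omega_\tau|\ge C_0\rho.\label{eq:G2}
\end{align}
Let $z\in J\times\R^n$. By \eqref{eq:Expansion} and \eqref{eq:Decay},
\[
|v_\tau(z)|\les R^{-d/2}\int|F(w)|\sum_{T\in\T_\tau}\big(\Phi_T(z)\Phi_T(w)\big)^{-M}dw.
\]
By \eqref{eq:Phi1} and \eqref{eq:Sums}, the inner sum is $\les\Gamma_\tau(z-w)$, even with $M-1$ in place of $M$. In particular,
\begin{equation}\label{eq:Cones}
|v_\tau(z)|\les R^{-d/2}\int|F(w)|\,\Gamma_\tau(z-w)\,dw.
\end{equation}
Next let $T_0\in\T_\tau$ minimize $|x-x_T(t)|$. For $T\in\T_\tau$ and $0\le s\le R$ we have
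\[
|y-x_{T_0}(s)|\le|y-x_T(s)|+2|x-x_T(t)|+C\rho.
\]
Thus $\langle(y-x_{T_0}(s))/\rho\rangle^2\les\Phi_T(z)\Phi_T(w)$. We spend the spare power of $\Phi_T(z)\Phi_T(w)$ on this weight. Then $\Gamma_\tau\les1$ and \eqref{eq:Mass} give
\begin{equation}\label{eq:SupTau}
|v_\tau(z)|\les R^{-d/2}\mathfrak m.
\end{equation}

\emph{Step 3: Energy on one cone.} Let $\tau\sim\tau'$ and $w\in[0,R]\times\R^n$. We claim that
\begin{equation}\label{eq:OneCone}
\int_{J\times\R^n}\Gamma_\tau(z-w)|v_{\tau'}(z)|^2\,dz\les\nu^{-2}\sum_{T\in\T_{\tau'}}|c_T|^2\Big\langle\frac{y-x_T(s)}\rho\Big\rangle^{-2}.
\end{equation}
Let $C_1$ be large in terms of $A$ and $C_0$. Let $\T^0$ consist of the $T\in\T_{\tau'}$ with $|y-x_T(s)|\le C_1\rho$. For $j\ge1$, let $\T^j$ consist of those with $2^{j-1}C_1\rho<|y-x_T(s)|\le2^jC_1\rho$. By the triangle and Cauchy--Schwarz inequalities, it suffices to show
\begin{equation}\label{eq:OneConej}
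\int_{J\times\R^n}\Gamma_\tau(z-w)|v_{\T^j}(z)|^2\,dz\les2^{-4j}\nu^{-2}\cE(\T^j).
\end{equation}
Note that $R=4^i\nu^{-2}$. Put
\[
X_j=\{z\in J\times\R^n:|x-y-(t-s)\omega_\tau|\le2^jC_0\rho\}.
\]
Outside $X_j$ we have $\Gamma_\tau(z-w)\les2^{-4(i+j)}$ by \eqref{eq:G2}. By \eqref{eq:Bessel}, this region contributes at most $CR\,2^{-4(i+j)}\cE(\T^j)$, which is acceptable.

If $j\ge1$ and $z\in X_j$, then $|x-x_T(t)|\ge2^j\rho$ for all $T\in\T^j$, by the choice of $C_1$. So $\Phi_T(z)\ge4^{i+j}$. As $\tau'$ has at most $2^{id}$ elements, \eqref{eq:Sums} gives $\sum_{T\in\T^j}\Phi_T(z)^{-M}\les2^{-4(i+j)}$. By \eqref{eq:Decay} and the Cauchy--Schwarz inequality,
\[
|v_{\T^j}(z)|^2\les2^{-4(i+j)}R^{-d/2}\sum_{T\in\T^j}|c_T|^2\Phi_T(z)^{-M}.
\]
Integration with \eqref{eq:Sums} again gives $CR\,2^{-4(i+j)}\cE(\T^j)$.

It remains to treat $j=0$ and $z\in X_0$. If $i=0$, we use $\Gamma_\tau\les1$, \eqref{eq:Bessel}, and $R=\nu^{-2}$. Let $i\ge1$. On $X_0$ we have $|\frac{x-y}{|x-y|}-\omega_\tau|\le2C_0\nu$, while the frequencies of $v_{\T^0}$ have directions within $C(n)\nu$ of $\omega_{\tau'}$. For large $A$, Lemma \ref{lem:Flux} therefore applies with $\omega=\omega_\tau$ and $\omega'=\omega_{\tau'}$. We substitute $t=s+\sigma+|x-y|$, use \eqref{eq:G1}, and apply the lemma with vertex $(s+\sigma,y)$. The contribution of $X_0$ is at most
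\[
C\int_\R\langle\sigma\rangle^{-2}\,\nu^{-2}\cE(\T^0)\,d\sigma.
\]
This proves \eqref{eq:OneConej}, and hence \eqref{eq:OneCone}.

\emph{Step 4: Summation.} In $|v_\tau|^2|v_{\tau'}|^2$ we bound one factor $|v_\tau|$ by \eqref{eq:SupTau} and the other by \eqref{eq:Cones}. Then \eqref{eq:OneCone} and \eqref{eq:Mass} yield
\[
\|v_\tau v_{\tau'}\|_{L^2(J\times\R^n)}^2\les R^{-d}\nu^{-2}\mathfrak m^2\cE(\T_{\tau'})=R^{2-d}\min(H,\nu^{-1})^2\cE(\T_{\tau'}).
\]
We insert this into \eqref{eq:Whitney}. Each $\tau'$ has $O(1)$ partners $\tau$, and
\[
\sum_{i\ge0}\min(H,2^{-i}R^{1/2})\les H\lambda(H).\qedhere
\]
\end{proof}

\subsection{Packets of high density}

We first show that the dense lines through a given point have few directions. For $w=(s,y)\in[0,R]\times\R^n$ let $\Omega_H(w)$ be the set of unit vectors $\omega$ for which the line $s'\mapsto y+(s'-s)\omega$ has density $\cM>H$.

\begin{lemma}\label{lem:Cover}
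The set $\Omega_H(w)$ is covered by balls of radii $\alpha_l\ge R^{-1/2}$ with $\sum_l\alpha_l\les\lambda(H)^2/H$.
\end{lemma}

\begin{proof}
Put $S_0=R^{1/2}H/4$. Let $\pi$ be the image of the measure
\[
1_{|s'-s|\ge S_0}\,|s'-s|^{-1}|F(w')|\,dw'
\]
under the map $w'\mapsto(y'-y)/(s'-s)$. Since $\|F(s')\|_{L^1}\le1$, the total mass of $\pi$ is $\les\lambda(H)$.

Let $\omega\in\Omega_H(w)$. For some $\rho\ge R^{1/2}$, the integral of $|F|$ over the tube $|y'-y-(s'-s)\omega|\le\rho$ exceeds $\rho H$. The times $|s'-s|<S_0$ contribute at most $2S_0\le\rho H/2$. The other times fall into $O(\lambda(H))$ ranges $S\le|s'-s|<2S$ with $S_0\le S\le R$. Each range contributes at most $2S\,\pi(\overline B(\omega,\rho/S))$. So there is a radius $\alpha=\rho/S\ge R^{-1/2}$ with
\[
\pi(\overline B(\omega,\alpha))\gtrsim\alpha H/\lambda(H).
\]
These radii are bounded. By the Vitali covering lemma, we can select disjoint balls of this kind whose five-fold dilates cover $\Omega_H(w)$. Summing the last inequality over them proves the lemma.
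\end{proof}

\begin{lemma}\label{lem:Cap}
Let $B\subset\R^n$ be a ball of radius $\alpha\ge R^{-1/2}$, and let $w\in[0,R]\times\R^n$. Then
\[
R^{-d/2}\sum_{k:\,\omega_k\in B}\int|F(w')|\,\Phi_{\omega_k}(w'-w)^{-2}\,dw'\les\alpha^{d-2}\log(2+\alpha^2R).
\]
\end{lemma}

\begin{proof}
Write $w'-w=(h,Y)$. By \eqref{eq:Phi2},
\[
R^{-d/2}\sum_{k:\,\omega_k\in B}\Phi_{\omega_k}(h,Y)^{-2}\les I:=\int_{\mathbb S^d\cap2B}\langle h-Y\cdot\omega\rangle^{-2}\,d\omega.
\]
We claim that $I\les\min(\alpha^d,\alpha^{d-2}/|h|)$. The first bound is clear. If $|Y|<|h|/2$, then $I\les\min(\alpha,1)^d\langle h\rangle^{-2}$, which gives the second.

Let $|Y|\ge|h|/2>0$ and $e=Y/|Y|$. The level set $\omega\cdot e=\cos\vartheta$ meets $2B$ in $(d-1)$-dimensional measure $\les\min(\sin\vartheta,\alpha)^{d-1}$. By the coarea formula, the distribution of $\omega\cdot e$ on $\mathbb S^d\cap2B$ has density
\[
\les\frac{\min(\sin\vartheta,\alpha)^{d-1}}{\sin\vartheta}\le\alpha^{d-2}.
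\]
Hence $I\les\alpha^{d-2}/|Y|$, and the claim follows. We conclude by using $\|F(s')\|_{L^1}\le1$ and integrating over $|h|\le R$.
\end{proof}

\begin{proposition}\label{prop:Heavy}
For every $H>0$,
\[
\sum_{T:\,\cM(T)>H}|c_T|^2\les\lambda(H)^{2d}\,L\,H^{2-d}.
\]
\end{proposition}

\begin{proof}
Since $d\ge3$, we have $\sum_l\alpha_l^{d-2}\le(\sum_l\alpha_l)^{d-2}$. The radii in Lemma \ref{lem:Cover} satisfy $\log(2+\alpha_l^2R)\les\lambda(H)$. So the two lemmas give
\begin{equation}\label{eq:Rich}
R^{-d/2}\sum_{k:\,\omega_k\in\Omega_H(w)}\int|F(w')|\,\Phi_{\omega_k}(w'-w)^{-2}\,dw'\les\lambda(H)^{2d}H^{2-d}.
\end{equation}
By \eqref{eq:Expansion} and \eqref{eq:Decay},
\[
\sum_{\cM(T)>H}|c_T|^2\les R^{-d/2}\iint|F(w)||F(w')|\sum_{\cM(T)>H}\big(\Phi_T(w)\Phi_T(w')\big)^{-M}\,dw'\,dw.
\]
Fix $w$. Let $T=(k,a)$ satisfy $\cM(T)>H$ and $4^{j-1}<\Phi_T(w)\le4^j$, $j\ge0$. Then $|y-x_T(s)|\le2^jR^{1/2}$. A tube of radius $\rho\ge R^{1/2}$ about the axis of $T$ thus lies in the parallel tube of radius $2^{j+1}\rho$ through $w$. It follows that $\omega_k\in\Omega_{2^{-j-1}H}(w)$. By \eqref{eq:Phi1} and \eqref{eq:Sums}, the inner sum is
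\[
\les\sum_{j\ge0}4^{-jn}\sum_{k:\,\omega_k\in\Omega_{2^{-j-1}H}(w)}\Phi_{\omega_k}(w'-w)^{-2}.
\]
We apply \eqref{eq:Rich} with $2^{-j-1}H$ in place of $H$. This costs a factor $\les(1+j)^{2d}2^{j(d-2)}$, so the series converges. Finally, $\int|F|\,dw\le L$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Vertex}}

Put $H_l=2^l\delta^{-1}$. Let $\T_0=\{T:\cM(T)\le H_0\}$ and $\T_l=\{T:H_{l-1}<\cM(T)\le H_l\}$ for $l\ge1$. As $\cM\le R^{1/2}=NH_0$, only $O(\log2N)$ of these families are non-empty. Also $\lambda(H_l)\les\log2N$.

We use \eqref{eq:Energy} for $l=0$ and Proposition \ref{prop:Heavy} for $l\ge1$. In both cases
\[
\cE(\T_l)\les(\log2N)^{2d}LH_l^{2-d}.
\]
H\"older's inequality, \eqref{eq:Bessel}, and Proposition \ref{prop:Light} now give
\begin{align*}
\|v_{\T_l}\|_{L^{2d}_t(J;L^{2d/(d-1)}_x)}&\le\|v_{\T_l}\|_{L^\infty_tL^2_x}^{1-2/d}\,\|v_{\T_l}\|_{L^4(J\times\R^n)}^{2/d}\\
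&\les(\log2N)^{1/d}\,\cE(\T_l)^{\frac{d-1}{2d}}\big(R^{2-d}H_l^2\big)^{\frac1{2d}}\\
&\les(\log2N)^CR^{\frac{2-d}{2d}}L^{\frac{d-1}{2d}}H_l^{-\frac{d-3}2}.
\end{align*}
Since $d\ge3$ and $H_l\ge\delta^{-1}$, the last factor is at most $\delta^{(d-3)/2}$. Summing in $l$ proves the proposition. With it, Theorems \ref{thm:Main}(ii) and \ref{thm:Cone} are established. \qed

\section{Necessary conditions}\label{sec:Necessary}

We prove Theorem \ref{thm:Main}(i). Suppose that \eqref{eq:S} holds, and fix a real $\beta\in C_c^\infty((\frac12,2))$, $\beta\ne0$. Let $K(t,x)$ be the kernel of $1_{t>0}\sin(t|D|)\beta(|D|)$. Applying \eqref{eq:S} to $|D|^\mu\beta(|D|)F$, we get
\begin{equation}\label{eq:Conv}
\|K*F\|_{L^q_tL^r_x}\les\|F\|_{L^{\tq'}_tL^{\tr'}_x}.
\end{equation}
By duality, \eqref{eq:Conv} also holds with $(q,r)$ and $(\tq,\tr)$ exchanged. So it is enough to derive \eqref{C1}--\eqref{C6}. Adding $j$ widely separated time translates of one function gives $j^{1/q}\les j^{1/\tq'}$. This is \eqref{C1}.

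\subsection{Null separated sets}

For $t\sim|x|\sim R\gg1$, the asymptotics of the Fourier transform of the surface measure on $\mathbb S^d$ give
\[
K(t,x)=|x|^{-d/2}k_0(t-|x|)+O(R^{-d/2-1}).
\]
Here $k_0(\sigma)=\operatorname{Im}\big(c_n\int e^{-i\sigma\lambda}\lambda^{d/2}\beta(\lambda)\,d\lambda\big)$ with $c_n\ne0$. The continuous function $k_0$ is not identically zero, because $\beta$ is supported in a half-line. Choose $\sigma_0$ and $c_0>0$ such that $k_0$ has no zero in $[\sigma_0-c_0,\sigma_0+c_0]$.

Suppose that $W,Z\subset\R^{1+n}$ satisfy
\begin{equation}\label{eq:Null}
t-s\sim R,\qquad\big|t-s-|x-y|\big|\le c_0\qquad\text{for all }(s,y)\in W,\ (t,x)\in Z.
\end{equation}
Then $|K*1_W|\gtrsim R^{-d/2}|W|$ on $Z+(\sigma_0,0)$, and \eqref{eq:Conv} implies
\begin{equation}\label{eq:Test}
R^{-d/2}|W|\,\|1_Z\|_{L^q_tL^r_x}\les\|1_W\|_{L^{\tq'}_tL^{\tr'}_x}.
\end{equation}
In the examples, $x=(x_1,\bar x)\in\R\times\R^d$, the constant $c>0$ is small, and $R\to\infty$.

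\subsection{The classical examples}

Knapp's example is
\begin{align*}
W&=\{0\le s\le R,\ |y_1-s|\le c,\ |\bar y|\le cR^{1/2}\},\\
Z&=\{2R\le t\le3R,\ |x_1-t|\le c,\ |\bar x|\le cR^{1/2}\}.
\end{align*}
Here \eqref{eq:Test} reads $R^{1+\frac1q+\frac d{2r}}\les R^{\frac1{\tq'}+\frac d{2\tr'}}$, which gives \eqref{C2}.

Next let $W$ be the ball of radius $c$ at the origin, and $Z=\{R\le t\le2R,\ |t-|x||\le c\}$. Then $R^{-\frac d2+\frac1q+\frac dr}\les1$, which gives \eqref{C3}.

\subsection{Focusing on a sphere of codimension two}

Let
\begin{align*}
W&=\big\{R\le y_1\le2R,\ |\bar y|\le c,\ |s+(R^2+y_1^2)^{1/2}|\le c\big\},\\
Z&=\big\{|t|\le c,\ |x_1|\le c,\ ||\bar x|-R|\le c\big\}.
\end{align*}
Both $t-s$ and $|x-y|$ equal $(R^2+y_1^2)^{1/2}+O(c)$, so \eqref{eq:Null} holds. The set $W$ has measure $\sim R$ and duration $\sim R$, and its time slices have measure $O(1)$. Thus $R^{1-\frac d2+\frac{d-1}r}\les R^{1/\tq'}$. This gives \eqref{C5}.

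\subsection{A source moving faster than the waves}

Let
\begin{align*}
W&=\{|s|\le cR^{1/2},\ |y-2se_1|\le c\},\\
Z&=\{R\le t\le2R,\ |t-|x||\le c,\ |x_1-t/2|\le cR^{1/2}\}.
\end{align*}
On these sets
\[
(t-s)^2-|x-2se_1|^2=t^2-|x|^2-2s(t-2x_1)-3s^2=O(cR),
\]
so \eqref{eq:Null} holds. We have $|W|\sim R^{1/2}$, and the time slices of $Z$ have measure $\sim R^{d-1/2}$. Hence
\[
R^{\frac{1-d}2+\frac1q+\frac{d-1/2}r}\les R^{\frac1{2\tq'}},
\]
which gives \eqref{C6}.

Finally, we prolong the motion so that it produces a Mach cone. Let $W_j,Z_j$ be the translates of the last two sets by $(s_j,2s_je_1)$, where $s_j=jR^{1/2}$ and $0\le s_j\le R/10$. The $W_j$ are disjoint in time. The $Z_j$ are disjoint, since $|x_1-\frac t2-\frac32s_j|\le cR^{1/2}$ on $Z_j$. For $\frac{11}{10}R\le t\le2R$, the time slices of $\bigcup_jZ_j$ have measure $\sim R^d$.

Let $F=\sum_j\epsilon_j1_{W_j}$ with independent random signs. On $\bigcup_jZ_j+(\sigma_0,0)$ we have
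\[
\mathbb E|K*F|\ge\max_j|K*1_{W_j}|\gtrsim R^{\frac{1-d}2}.
\]
Minkowski's inequality and \eqref{eq:Conv} yield $R^{\frac{1-d}2+\frac1q+\frac dr}\les R^{1/\tq'}$. This gives \eqref{C4} and ends the proof of Theorem \ref{thm:Main}. \qed

\end{document}
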